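\documentclass{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,stmaryrd}
\usepackage{hyperref}

\newcommand{\lrb}[1]{\llbracket#1\rrbracket}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\width}{width}
\DeclareMathOperator{\SI}{SumIndex}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\title{Approximate Distance Labeling in Sparse Graphs:\\
A Stretch Threshold and a Truly Sublinear Protocol for Sum-Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kopelowitz, Korin, and Roditty proved that distance labels of stretch below $1+1/k$ for unweighted graphs with $O(n^{1+1/k})$ edges need $\SI(n)/2^{O_k(\sqrt{\log n})}$ bits, for infinitely many $n$. This is $n^{1-o(1)}$ under the conjecture that the Sum-Index communication problem needs $n^{1-o(1)}$ bits.

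We extend their bound to every stretch below $1+2/(2k-1)$ and every large $n$. For hub labelings we show that this is exactly the stretch at which near-linear labels stop being necessary.

We then disprove the conjecture: $\SI(n)=O(n^{0.84})$. The best previous upper bound, from 1996, was $n^{1-o(1)}$. We also give an $O(n^{0.99})$ protocol for three-party pointer jumping, and use it to show that the hard instances themselves have truly sublinear labels for every constant stretch above $1$. Finally, we prove an unconditional lower bound of $\Omega(\sqrt{m\log n})$ bits for sparse graphs with $m$ edges and stretch below $2$.
\end{abstract}

\section{Introduction}

A distance labeling scheme stores a graph's metric in its vertices. Every vertex receives a binary label, and a decoder that sees only the labels of $u$ and $v$ returns an estimate $\hat d(u,v)$. The scheme has \emph{stretch} $t$ if $\dist(u,v)\le \hat d(u,v)\le t\cdot\dist(u,v)$ for all pairs, in every graph of the family it serves. All graphs in this paper are unweighted and undirected, and have $n$ vertices and $m$ edges.

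\paragraph{Schemes for general and sparse graphs.}
In general graphs, the optimal size of exact labels is $\Theta(n)$ bits~\cite{GPPR,AGHP}. For $m=O(n)$, exact labels of $o(n)$ bits exist~\cite{ADKP,GKU}, but it is open whether they can be \emph{truly sublinear}, that is, of size $O(n^{1-\delta})$ for a constant $\delta>0$. Counting gives a lower bound of $\Omega(\sqrt m)$, which is $\Omega(\sqrt n)$ in this case~\cite{GPPR}.

\paragraph{Sum-Index.}
The evidence for a much larger lower bound comes from the following problem. We write $\lrb n=\{0,\dots,n-1\}$.

\begin{definition}[Sum-Index]
Alice holds $S\in\{0,1\}^n$ and $i\in\lrb n$. Bob holds the same $S$ and $j\in\lrb n$. Each sends one message to a referee, who has to announce $S[(i+j)\bmod n]$. We denote by $\SI(n)$ the least $c$ for which some deterministic protocol never uses a message longer than $c$ bits.
\end{definition}

The known bounds are $\Omega(\sqrt n)$~\cite{PRS,BGKL} and Ambainis's $n/2^{\Omega(\sqrt{\log n})}$~\cite{Amb}. Kosowski, Uzna\'nski, and Viennot~\cite{KUV} showed that exact labels for graphs of maximum degree $3$ need $\SI(n)/2^{O(\sqrt{\log n})}$ bits. Kopelowitz, Korin, and Roditty~\cite{KKR} obtained such a bound for constant stretch: for each $k\ge1$ and infinitely many $n$, stretch below $1+1/k$ on graphs with $O(n^{1+1/k})$ edges requires $\SI(n)/2^{O_k(\sqrt{\log n})}$ bits. They conclude that near-linear labels are necessary under the conjecture $\SI(n)=n^{1-o(1)}$.

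\subsection{Our Results}

We first strengthen the main theorem of~\cite{KKR}, in the stretch and in the range of $n$.

\begin{theorem}\label{thm:lb}
For every integer $k\ge1$ there is $C_k>0$ such that the following holds for all sufficiently large $n$. Every distance labeling scheme of stretch strictly below $1+\frac{2}{2k-1}$ for $n$-vertex graphs with at most $n^{1+1/k}$ edges has maximum label size at least
\[
\SI(n)\big/2^{C_k\sqrt{\log n}}.
\]
\end{theorem}

For example, with $n^{3/2}$ edges the stretch rises from $3/2$ to $5/3$. The new value is the last one at which a near-linear bound is possible. For hub labelings (defined in Section~\ref{sec:prelim}) it is an exact threshold at every density.

\begin{theorem}\label{thm:hub}
Fix $0<\alpha\le1$, and let $k=\lceil1/\alpha\rceil$ and $\delta=\min\{\frac1{2k},\frac{1-(k-1)\alpha}{k}\}>0$.
\begin{enumerate}
\item For every large $n$, some graph with at most $n^{1+\alpha}$ edges requires $n/2^{O_k(\sqrt{\log n})}$ hubs per vertex on average, for every stretch strictly below $1+\frac2{2k-1}$.
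\item Every graph with $O(n^{1+\alpha})$ edges has a hub labeling of stretch $1+\frac2{2k-1}$ with $O(n^{1-\delta}\log n)$ hubs per vertex.
\end{enumerate}
\end{theorem}

\paragraph{The conjecture is false.}
To obtain the same threshold for arbitrary labels, one would like to prove the Sum-Index conjecture. Our central result refutes it.

\begin{theorem}\label{thm:si}
$\SI(n)=O\big(n^{\log_2(4/\sqrt5)}\log^2n\big)=O(n^{0.84})$.
\end{theorem}

So the reductions of~\cite{KUV,KKR}, and Theorem~\ref{thm:lb} as well, can never give a bound above $n^{0.84}$. A polynomial saving was known for the analogous problem over $\mathbb Z_2^t$, where $O(n^{0.73})$ bits suffice~\cite{BGKL,AL}. To our knowledge none was known over cyclic groups.

\paragraph{The hard instances are easy.}
Replacing $i+j$ by a more complicated address does not restore the conjecture. In \emph{pointer jumping}, Alice holds $S\in\{0,1\}^n$ and $f:\lrb n\to\lrb n$, and Bob holds $S$ and $i\in\lrb n$. The referee holds $f$ and $i$, receives one message from each player, and has to announce $S[f(i)]$. This problem contains the task of computing $S[h(u,v)]$ for any fixed table $h:\lrb n^2\to\lrb n$. The best bound we know of is $O(n\log\log n/\log n)$~\cite{PRS,BS}.

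\begin{theorem}\label{thm:pj}
Pointer jumping has a deterministic protocol with messages of $O(n^{0.99})$ bits.
\end{theorem}

A \emph{switched family} is given by an arbitrary $n$-vertex graph $G_0$ and, for each edge $e$, a set $\sigma(e)\subseteq\lrb n$ of at most two \emph{switches}. Its members are the graphs $G_S$, for $S\subseteq\lrb n$, that keep exactly the edges with $\sigma(e)\subseteq S$. Isolating vertices of a fixed graph gives a switched family. The instances behind the main theorem of~\cite{KKR} and behind Theorem~\ref{thm:lb} are switched families too.

\begin{theorem}\label{thm:switch}
For every $\varepsilon>0$ there is $\delta>0$ such that every switched family has a distance labeling scheme with stretch $1+\varepsilon$ and labels of $O_\varepsilon(n^{1-\delta})$ bits.
\end{theorem}

\paragraph{An unconditional bound.}
With the known lower bound on $\SI(n)$, the theorem of~\cite{KKR} gives $n^{1/2-o(1)}$. The next theorem improves on this and on the counting bound $\Omega(\sqrt m)$, even for $m=n$.

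\begin{theorem}\label{thm:uncond}
Fix $\eta>0$ and let $n\le m\le n^{2-\eta}$. Every scheme of stretch strictly below $2$ for graphs with $n$ vertices and at most $m$ edges has maximum label size $\Omega_\eta(\sqrt{m\log n})$.
\end{theorem}

We do not determine the optimal size of arbitrary labels below the threshold. Section~\ref{sec:discussion} describes the remaining gap.

\subsection{Technical overview}

\paragraph{Saving a layer.}
The layered graph of~\cite{KKR}, which builds on~\cite{BRR}, changes each of $k$ coordinates twice along a path. It uses a progression-free set to make the path unique, and stores the bits of $S$ on middle vertices. We store the bits on middle \emph{edges}. One coordinate then needs to change only once, and the gap to be detected becomes $2k-1$ versus $2k+1$. The advantage of an odd number of edge layers was noted in~\cite{KKR} for a three-edge-layer construction from~\cite{BRR}.

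\paragraph{Avoiding carries.}
The protocols over $\mathbb Z_2^t$~\cite{BGKL,AL} interpolate $S$ on a Hamming ball by a low-degree polynomial, and divide its monomials between the players. Over the integers, carries destroy the low degree. We therefore restrict to pairs $(x,-y)$ in which the binary digits of $y$ are a subset of those of $x$, so that $x-y$ is computed without borrowing. Random shifts bring every input into this set. The number of shifts is large, but the polynomial saves more than they cost. The same shifting lemma serves the lower bound and the upper bound.

\paragraph{Arbitrary addresses.}
For pointer jumping, Alice sends parities and Bob sends the bits needed to cancel the unwanted terms, as in~\cite{PRS}. We hash the pairs $(i,f(i))$ into a grid, and form the parities along the induced matchings of Alon, Moitra, and Sudakov~\cite[Section~2.2]{AMS}. Such matchings were used in this way for coded caching by Shanmugam, Tulino, and Dimakis~\cite{STD}. For Theorem~\ref{thm:switch}, a short advice string reduces each small-distance query to a few switches, which are then read by pointer jumping.

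\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and positions in a string of length $n$ are taken modulo $n$. A string of at most $c$ bits can be padded reversibly to exactly $c+1$ bits, so concatenated messages can be parsed.

\paragraph{Hub labelings.}
A hub labeling stores at each vertex a set of vertices, its \emph{hubs}, with the distances to them. The estimate for $u,v$ is the minimum of $\dist(u,h)+\dist(h,v)$ over their common hubs $h$. It is never smaller than $\dist(u,v)$.

\paragraph{Standard estimates.}
Let $H$ be the binary entropy function. For integers $0\le d\le r/2$,
\begin{equation}\label{eq:entropy}
\frac{2^{rH(d/r)}}{r+1}\le\binom rd\le\sum_{i\le d}\binom ri\le2^{rH(d/r)}.
\end{equation}
We use the Chernoff bound in this form: a binomial variable with mean at most $\mu$ reaches $6\mu$ with probability at most $2^{-6\mu}$.

\paragraph{Progression-free sets.}
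A set $A$ of integers is \emph{$3$-AP-free} if $a'+a''=2a$ with $a,a',a''\in A$ implies $a'=a''=a$. Behrend~\cite{Beh} constructed such sets $A\subseteq\lrb N$ with $|A|\ge N/2^{O(\sqrt{\log N})}$.

\section{Layered Graphs with an Odd Number of Edge Layers}\label{sec:graph}

Fix $k\ge1$ and a large $n$. Let $N=\lfloor(n/2k)^{1/k}/3\rfloor$ and $B=3N$, and let $A\subseteq\lrb N$ be a Behrend set. The graph $G_0$ has the vertices $(\ell,\vec z,c)$, where $\ell\in\lrb{2k}$ is the \emph{layer}, $\vec z\in\lrb B^{k-1}$, and $c\in\lrb B$. We add isolated vertices to reach exactly $n$. There are two kinds of edges.
\begin{itemize}
\item For $b\in\lrb{k-1}$, $\ell\in\{b,k+b\}$, and $a\in A$, join $(\ell,\vec z,c)$ to $(\ell+1,\vec z+a\vec e_b,c)$ whenever the latter is a vertex. Here $\vec e_b$ is the $b$-th unit vector.
\item For all $\vec z,c,c'$, join $(k-1,\vec z,c)$ to $(k,\vec z,c')$. These are the \emph{middle edges}.
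\end{itemize}
For $\vec x\in\lrb N^{k-1}$, $\vec a\in A^{k-1}$, and $c,c'\in\lrb B$, we call $u=(0,\vec x,c)$ and $v=(2k-1,\vec x+2\vec a,c')$ a \emph{critical pair}.

\begin{lemma}\label{lem:graph}
The graph $G_0$ has at most $n^{1+1/k}$ edges and at least $n^2/2^{O_k(\sqrt{\log n})}$ critical pairs. A critical pair as above is joined by exactly one walk of length less than $2k+1$. This walk has length $2k-1$, and its middle edge joins $(k-1,\vec x+\vec a,c)$ to $(k,\vec x+\vec a,c')$.
\end{lemma}

\begin{proof}
There are $2kB^k\le n$ layered vertices, and each has at most $B\le n^{1/k}$ neighbors in the next layer. The number of critical pairs is $(N|A|)^{k-1}B^2=9N^{2k}(|A|/N)^{k-1}$, and $N^k=\Omega_k(n)$.

Edges join consecutive layers, so a walk from $u$ to $v$ has odd length at least $2k-1$. If its length is less than $2k+1$, it moves forward at every step. It then increases coordinate $b$ exactly twice, by elements $a',a''\in A$ with $a'+a''=2a_b$. Hence $a'=a''=a_b$. The last coordinate changes only on the middle edge, so the walk is determined. It exists because $x_b+2a_b<B$ for every $b$.
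\end{proof}

\section{A Reduction Between Sum-Index Variants}\label{sec:reduction}

For a nonempty set $\cP\subseteq\mathbb Z_n^2$, let $\SI_\cP(n)$ be the complexity of Sum-Index when $(i,j)\in\cP$ is promised and the referee is told $i$ and $j$. Let $\width(\cP)$ be the size of the larger of the two coordinate projections of $\cP$.

The following lemma refines the shifting argument of~\cite{KKR}. Both inputs are shifted, and each player pays only for the shifts that are relevant to their own input.

\begin{lemma}\label{lem:cover}
For $n\ge2$ and every nonempty $\cP\subseteq\mathbb Z_n^2$,
\[
\SI(n)=O\!\left(\frac{n\cdot\width(\cP)}{|\cP|}\,\log n\right)\cdot\big(\SI_\cP(n)+1\big).
\]
\end{lemma}

\begin{proof}
Let $X,Y$ be the projections of $\cP$. Put $R=\lceil3n^2\ln n/|\cP|\rceil$ and $\mu=R\cdot\width(\cP)/n$. Since $|\cP|\le n\cdot\width(\cP)$, we have $\mu\ge3\ln n$. Choose independent uniform pairs $(s_r,t_r)\in\mathbb Z_n^2$ for $r\in\lrb R$.

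For a fixed $(i,j)$, the probability that no $r$ satisfies $(i+s_r,j+t_r)\in\cP$ is at most $e^{-R|\cP|/n^2}\le n^{-3}$. For a fixed $i$, the number of $r$ with $i+s_r\in X$ reaches $6\mu$ with probability at most $2^{-6\mu}\le n^{-12}$. The same holds for a fixed $j$ and $Y$. By a union bound, we can fix shifts for which none of these events occurs for any input.

Define $S_r[z]=S[z-s_r-t_r]$. Alice sends $i$. For each $r$ with $i+s_r\in X$, in increasing order, she also sends her message in the restricted protocol on input $(S_r,i+s_r)$. Bob does the same with $j$, $Y$, and the shifts $t_r$. The referee picks an $r$ with $(i+s_r,j+t_r)\in\cP$ and recovers
\[
S_r[i+s_r+j+t_r]=S[i+j].
\]
Each player sends $O(\log n)$ bits and at most $6\mu$ restricted messages, which proves the bound.
\end{proof}

\section{Approximate Distance Labeling Lower Bounds}\label{sec:lb}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
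Give each layered vertex of $G_0$ the value
\[
\val(\ell,\vec z,c)=\sum_{b<k-1}z_bB^b+cB^{k-1}\in\lrb n .
\]
Vertices in the same layer have distinct values. The \emph{address} of a middle edge is the sum of the values of its endpoints, modulo $n$. Since $\vec x+(\vec x+2\vec a)=2(\vec x+\vec a)$, the middle edge used by a critical pair $(u,v)$ has address $\val(u)+\val(v)$.

For $S\in\{0,1\}^n$, obtain $G_S$ from $G_0$ by deleting each middle edge whose address holds a $0$ in $S$. By Lemma~\ref{lem:graph}, a critical pair has distance $2k-1$ in $G_S$ if $S[\val(u)+\val(v)]=1$. Otherwise its distance is at least $2k+1$, possibly infinite. An estimate of stretch below $\frac{2k+1}{2k-1}=1+\frac2{2k-1}$ is less than $2k+1$ exactly in the first case.

Let $\cP$ consist of the pairs $(\val(u),\val(v))$ for critical $(u,v)$, and let $L\ge1$ be the maximum label size. On input $(i,j)\in\cP$, Alice sends the label in $G_S$ of the first-layer vertex of value $i$. Bob sends the label of the last-layer vertex of value $j$. This shows that $\SI_\cP(n)\le L$. We have $\width(\cP)\le n$ and $|\cP|\ge n^2/2^{O_k(\sqrt{\log n})}$, so Lemma~\ref{lem:cover} gives $\SI(n)\le2^{O_k(\sqrt{\log n})}\cdot L$.
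\end{proof}

The unconditional bound combines the counting method of~\cite{GPPR} with Lupanov's depth-two representation of a Boolean matrix~\cite{Lup}.

\begin{proof}[Proof of Theorem~\ref{thm:uncond}]
Assume that $n$ is large. Let $b=\lfloor\frac\eta4\log n\rfloor$, and let $K$ be the largest multiple of $b$ with $K^2\le mb/2$. Then $K=\Theta_\eta(\sqrt{m\log n})$ and $K2^b=o(n)$.

Given a $K\times K$ Boolean matrix, create a vertex for each row and each column. Split the columns into $K/b$ blocks of size $b$. For each block and each subset of it, create a middle vertex adjacent to the columns in that subset. For each row and each block, join the row to the middle vertex representing its $1$-entries in that block. This uses $o(n)$ vertices and at most $K^2/b+K2^b\le m$ edges. Add isolated vertices to reach $n$.

The graph is bipartite, with the middle vertices on one side. A row and a column are at distance $2$ if their entry is $1$, and at distance at least $4$ otherwise. Thus $2K$ labels of stretch below $2$ determine the matrix. If labels have at most $L$ bits, then $2K(L+1)\ge K^2$.
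\end{proof}

\section{A Truly Sublinear Protocol for Sum-Index}\label{sec:si}

Let $n\ge2^{10}$ and $\ell=\lfloor(\log n)/10\rfloor$. We identify a set $x\subseteq\lrb{10\ell}$ with its indicator vector over $\mathbb F_2$, and write $\langle x\rangle=\sum_{b\in x}2^b<n$. Define
\[
\cP=\big\{(\langle x\rangle,-\langle y\rangle)\ :\ y\subseteq x\subseteq\lrb{10\ell},\ |x|=6\ell,\ |y|=4\ell\big\}\subseteq\mathbb Z_n^2 .
\]
Both projections have size $\binom{10\ell}{4\ell}$, and each $x$ has $\binom{6\ell}{4\ell}$ partners. Therefore
\begin{equation}\label{eq:degree}
\frac{|\cP|}{\width(\cP)}=\binom{6\ell}{2\ell}.
\end{equation}

\begin{lemma}\label{lem:poly}
$\SI_\cP(n)\le\sum_{i\le\ell}\binom{6\ell}{i}$.
\end{lemma}

\begin{proof}
Both players can compute the following polynomial over $\mathbb F_2$:
\[
P(z)=\sum_{|I|\le2\ell}c_I\prod_{b\in I}z_b,\qquad c_I=\sum_{J\subseteq I}S[\langle J\rangle].
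\]
For every set $z$ of size at most $2\ell$,
\[
P(z)=\sum_{J\subseteq z}2^{|z|-|J|}S[\langle J\rangle]=S[\langle z\rangle].
\]
For a promised input, $x\setminus y$ has size $2\ell$. Its indicator vector is $x+y$, and $\langle x\setminus y\rangle=\langle x\rangle-\langle y\rangle$. So the required bit is $P(x+y)$.

Let $\xi,\zeta$ be two vectors of variables. The polynomial $P(\xi+\zeta)$ is multilinear and has total degree at most $2\ell$. Write it as $P_A(\xi,\zeta)+P_B(\xi,\zeta)$, where $P_A$ collects the monomials of degree at most $\ell$ in $\zeta$. Then $P_B$ has degree less than $\ell$ in $\xi$.

Alice substitutes $\xi=x$ into $P_A$, and sets $\zeta_b=0$ for all $b\notin x$. Bob substitutes $\zeta=y$ into $P_B$, and sets $\xi_b=1$ for all $b\in y$. Each is left with a multilinear polynomial of degree at most $\ell$ in $6\ell$ variables, and sends its coefficients.

Since $y\subseteq x$, the values that each player fixed agree with the other player's input. The referee knows $x$ and $y$, and so can evaluate $P_A(x,y)$ and $P_B(x,y)$. Their sum is $P(x+y)$.
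\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:si}]
We have $2^{6H(1/6)}=6^6/5^5$ and $2^{6H(1/3)}=6^6/2^{10}$. By Lemmas~\ref{lem:cover} and~\ref{lem:poly}, together with~\eqref{eq:entropy} and~\eqref{eq:degree},
\[
\SI(n)=O\!\left(n\log n\cdot\frac{(6^6/5^5)^\ell}{(6^6/2^{10})^\ell/(6\ell+1)}\right)
=O\!\left(n\log^2n\cdot\Big(\frac{2^{10}}{5^5}\Big)^{\ell}\right).
\]
As $2^{10\ell}=\Theta(n)$, this is $O\big((4/\sqrt5)^{\log n}\log^2n\big)$. Finally, $\log(4/\sqrt5)=0.8390\ldots<0.84$.
\end{proof}

\section{Consequences for 2-Hop Structures}\label{sec:hub}

\subsection{The Lower Bound}

We use the charging argument of~\cite{KUV,KKR} on the new graph.

\begin{proof}[Proof of Theorem~\ref{thm:hub}, part 1]
Since $\alpha\ge1/k$, the graph $G_0$ of Section~\ref{sec:graph} has at most $n^{1+\alpha}$ edges. A critical pair $(u,v)$ needs a common hub $h$ with $\dist(u,h)+\dist(h,v)<2k+1$. By Lemma~\ref{lem:graph}, $h$ lies on the unique short walk from $u$ to $v$.

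If $h$ is in layer $k$ or later, charge the pair to the entry $h$ in the label of $u$. In each coordinate $b$, the vertex $h$ exceeds $u$ by $a_b$ or by $2a_b$, and the layer of $h$ tells which. The last coordinate of $h$ is $c'$. So $u$ and $h$ determine $v$. If $h$ is in an earlier layer, then symmetrically $v$ and $h$ determine $u$, and we charge the entry $h$ in the label of $v$.

No entry is charged twice, so there are at least $n^2/2^{O_k(\sqrt{\log n})}$ entries.
\end{proof}

\subsection{A Matching Upper Bound}

Distant pairs are handled with the landmarks and vicinities familiar from distance oracles~\cite{TZ,PR}.

\begin{lemma}\label{lem:far}
Fix an integer $t\ge1$. Every graph has hub sets of size $O_t(n^{1-1/(t+1)}\log n)$ that give stretch $1+2/t$ for all pairs at finite distance at least $t$.
\end{lemma}

\begin{proof}
Let $b=\lceil n^{1/(t+1)}\rceil$. Let $\Gamma(v)$ consist of the $b$ vertices nearest to $v$, including $v$, or of the whole component of $v$ if it is smaller. Random sampling gives a set $Z$ of $O((n/b)\log n)$ vertices that meets every $\Gamma(v)$ of size $b$. Let $\Gamma^t(v)$ be the set reached from $v$ by applying $\Gamma$ $t$ times. It has at most $b^t$ elements. The hubs of $v$ are $Z\cup\Gamma^t(v)$.

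Take a shortest $u$--$v$ path of length $d\ge t$, and put $r=\lfloor d/t\rfloor\ge1$. Suppose that some vertex of the path has at least $b$ vertices within distance $r$. Then it has a member of $Z$ within distance $r$, and the estimate is at most $d+2r\le(1+2/t)d$.

Otherwise, for every vertex $z$ of the path, $\Gamma(z)$ contains the ball of radius $r$ around $z$. Since $d<t(r+1)\le2tr$, some vertex of the path is within distance $tr$ of both ends. It belongs to $\Gamma^t(u)\cap\Gamma^t(v)$, and the estimate is exact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hub}, part 2]
Apply Lemma~\ref{lem:far} with $t=2k-1$. It remains to handle distances at most $2k-2$. Let $\eta=(1-(k-1)\alpha)/k$, and call a vertex \emph{light} if its degree is at most $n^{\alpha+\eta}$.

Add the $O(n^{1-\eta})$ other vertices to every hub set. For each light $v$, also add all vertices reachable from $v$ by a path of at most $k-1$ edges through light vertices. There are $O(n^{(k-1)(\alpha+\eta)})=O(n^{1-\eta})$ of these.

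A shortest path with at most $2k-2$ edges either contains a vertex that is not light, or has a middle vertex that was added for both of its ends. In both cases the estimate is exact.
\end{proof}

\section{Short Labels for the Hard Instances}\label{sec:easy}

\subsection{Pointer Jumping}

Let $n$ be large, and let $\ell$ be the least multiple of $4$ with $2^{8\ell}\ge16n$. Put $Q=\lrb{16}^\ell$, so that $16n\le|Q|^2=O(n)$. Let $\kappa=1-H(1/4)>0.188$, and note that $2^{-\kappa\ell}\le n^{-0.023}$.

Two words of $Q$ are \emph{close} if they agree in at least $\ell/4$ positions. By~\eqref{eq:entropy}, a uniform word is close to a given word with probability at most
\begin{equation}\label{eq:close}
\binom{\ell}{\ell/4}16^{-\ell/4}\le2^{-\kappa\ell}\le n^{-0.023}.
\end{equation}
A \emph{cell} is a pair $(y,z)\in Q^2$. It is \emph{far} if $y$ and $z$ are not close. The next lemma is the code-based construction of~\cite{AMS}.

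\begin{lemma}\label{lem:classes}
The far cells can be partitioned into $O(n^{0.977})$ classes such that, for any distinct cells $(y,z)$ and $(y',z')$ in one class, $z'$ is close to $y$.
\end{lemma}

\begin{proof}
By the Gilbert--Varshamov bound, there is a linear code $C\subseteq\mathbb F_2^\ell$ with minimum distance at least $\ell/4$ and $|C|\ge2^{\kappa\ell}$. A codeword acts on a cell $(y,z)$ by exchanging $y_b$ and $z_b$ at every position $b$ of its support. This group action preserves the positions where $y$ and $z$ agree, so it maps far cells to far cells. The classes are its orbits on the far cells.

A nonzero codeword has at least $\ell/4$ positions in its support, so it moves every far cell. Hence there are $O(|Q|^2/|C|)=O(n^{0.977})$ orbits. If a nonzero codeword takes $(y,z)$ to $(y',z')$, then $z'$ agrees with $y$ on its whole support.
\end{proof}

A \emph{matching} is a subset of $\lrb n^2$ in which all first coordinates are distinct and all second coordinates are distinct.

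\begin{lemma}\label{lem:hash}
There are $R=O(\log n)$ pairs of maps $\beta_r,\gamma_r:\lrb n\to Q$ with the following properties.
\begin{enumerate}
\item For all $r$ and all $y\in Q$, at most $6n^{0.977}$ indices $j$ have $\gamma_r(j)$ close to $y$.
\item Every matching can be split into $O(\log n)$ parts, and each part can be assigned an $r$, so that $(i,j)\mapsto(\beta_r(i),\gamma_r(j))$ is injective on that part.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $R=\lceil2\log n\rceil+3$ and choose all maps independently and uniformly. The first property holds with probability $1-o(1)$, by~\eqref{eq:close}, the Chernoff bound, and a union bound.

Fix $r$ and a matching of size $p\ge1$. Its pairs are mapped to independent uniform cells, and each repeats an earlier cell with conditional probability at most $n/|Q|^2\le1/16$. So fewer than $p/2$ distinct cells occur with probability at most $2^p16^{-p/2}=2^{-p}$. The probability that some nonempty matching has this defect for all $r$ is at most $\sum_{p\ge1}n^{2p}2^{-Rp}\le1/7$.

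Fix maps for which the first property holds and no such matching exists. From any nonempty matching we can then remove at least half of the pairs as one part. Repeating this proves the second property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pj}]
For every $r$, Bob sends $S[j]$ for all $j$ such that $\gamma_r(j)$ is close to $\beta_r(i)$. This takes $O(n^{0.977}\log n)$ bits.

Alice first sends $S[j]$ for every $j$ with more than $n^{0.011}$ preimages under $f$. There are at most $n^{0.989}$ such $j$. The pairs $(i',f(i'))$ with any other value of $f(i')$ form a union of at most $n^{0.011}$ disjoint matchings. She splits these into parts by Lemma~\ref{lem:hash}, in a canonical way that the referee can reproduce from $f$. For every part and every class of Lemma~\ref{lem:classes}, she sends the parity of the bits $S[j']$ over the pairs $(i',j')$ of the part whose cell lies in the class. This takes $O(n^{0.988}\log n)$ bits.

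Suppose that Alice did not send $S[f(i)]$ directly. Consider the part containing $(i,f(i))$, its index $r$, and the cell $(y,z)=(\beta_r(i),\gamma_r(f(i)))$. If $z$ is close to $y$, Bob sent $S[f(i)]$. Otherwise, $S[f(i)]$ is a term of the parity for this part and the class of $(y,z)$. Every other term $S[j']$ comes from a different cell of that class. Hence $\gamma_r(j')$ is close to $y$, and Bob sent $S[j']$. The referee cancels these terms.
\end{proof}

\subsection{Switched Families}

We say that a set $S$ \emph{satisfies} a family of sets if some member of the family is a subset of $S$. The following lemma is proved in Appendix~\ref{app:advice}.

\begin{lemma}\label{lem:advice}
Fix $w\ge1$ and an integer $2\le\lambda\le n$. Let $\mathcal F$ be a fixed list of $n^{O(1)}$ families, each consisting of subsets of $\lrb n$ of size at most $w$. For every $S\subseteq\lrb n$ there is an advice string of $O_w((n/\lambda)\log n)$ bits with the following property. For each $F\in\mathcal F$, the advice determines a family $F^*$ of $O_w(\lambda^w)$ sets of size at most $w$, such that $S$ satisfies $F^*$ if and only if it satisfies $F$.
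\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:switch}]
Identify the vertices with $\lrb n$, and let $t=\lceil2/\varepsilon\rceil$. For vertices $u,v$ and $d<t$, let $F_{u,v,d}$ contain the set $\bigcup_{e\in\pi}\sigma(e)$ for each $u$--$v$ path $\pi$ of $G_0$ with at most $d$ edges. Then $\dist_{G_S}(u,v)\le d$ if and only if $S$ satisfies $F_{u,v,d}$. These families do not depend on $S$, so the decoder knows them.

Apply Lemma~\ref{lem:advice} with $w=2t$ and $\lambda=\lceil n^{1/(200t+100)}\rceil$. For each $u$ and $v$, the families $F^*_{u,v,d}$ with $d<t$ together involve at most $W=O_t(\lambda^{2t})$ switches. List them canonically as $f_{u,1}(v),\dots,f_{u,W}(v)$, padding with zeros. The advice determines all the functions $f_{u,s}:\lrb n\to\lrb n$.

View $S$ as a string. The label of $u$ contains:
\begin{itemize}
\item the name $u$ and the advice;
\item the hubs of Lemma~\ref{lem:far} in $G_S$, with their distances;
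\item Bob's message on $(S,u)$, and Alice's message on $(S,f_{u,s})$ for each $s\le W$, in the protocol of Theorem~\ref{thm:pj}.
\end{itemize}
Given the labels of $u$ and $v$, the decoder acts as the referee and learns the state of every switch $f_{u,s}(v)$. It can then test each $F^*_{u,v,d}$, which gives the exact distance whenever that is less than $t$. For all other pairs it returns the hub estimate, whose stretch is at most $1+2/t\le1+\varepsilon$. The label size is
\[
O_t\big((n/\lambda)\log n+n^{1-1/(t+1)}\log^2n+\lambda^{2t}n^{0.99}\big)=O_t\big(n^{1-1/(200t+100)}\log n\big).\qedhere
\]
\end{proof}

\section{Discussion: The Remaining Gap}\label{sec:discussion}

For $k\ge2$, $m=n^{1+1/k}$, and stretch below $1+2/(2k-1)$, we have shown that the optimal size of arbitrary labels is $\Omega(\sqrt{m\log n})$ and at least $\SI(n)/n^{o(1)}$. We know no truly sublinear upper bound. The proof of Theorem~\ref{thm:switch} uses a host graph known to the decoder, together with only $n$ switches, and we were unable to extend it to all sparse graphs. The exponent of Sum-Index is also open, between $1/2$ and $0.84$.

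There is a concrete obstacle to improving Theorem~\ref{thm:uncond} by a polynomial factor. The coded caching scheme of Maddah-Ali and Niesen~\cite{MN} shows that the bound is tight, up to a factor $O(\sqrt{\log n})$, when many graphs are labeled together.

\begin{observation}
Let $4\le n\le m\le n^2$, $t=\lceil n/\sqrt m\rceil$, and $M=\binom nt$. Any $M$ graphs on a common set of $n$ vertices, with at most $m$ edges each, have joint labels of $O(M\sqrt m\log n)$ bits that determine exact distances in all of them.
\end{observation}

\begin{proof}
Index the graphs as $G_T$, where $T$ ranges over the $t$-sets of vertices. A vertex $u$ stores its name and every $G_T$ with $u\in T$. For each $(t+1)$-set $T'$, it also stores the bitwise XOR of the encodings of $\dist_{G_{T'\setminus\{z\}}}(u,z)$ over $z\in T'$. The size is $O\big((\frac tn m+\frac nt)M\log n\big)$.

Consider a query $\dist_{G_T}(u,v)$. If $v\in T$, the label of $v$ contains $G_T$. Otherwise, take the word stored by $u$ for $T'=T\cup\{v\}$. Every term other than the desired one comes from a graph stored by $v$, and can be cancelled.
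\end{proof}

Consequently, a lower bound method that adds up over independent graphs, as counting does, cannot go beyond $O(\sqrt m\log n)$.

\appendix
\section{Proof of Lemma~\ref{lem:advice}}\label{app:advice}

The proof borrows the plucking of sunflowers from Razborov~\cite{Raz}, and the idea of recording only the informative answers from the container method~\cite{BMS,ST}. All choices below are made by fixed rules.

\paragraph{Batches.}
For $i\ge1$, an \emph{$i$-batch} is a family of exactly $\lambda^i$ sets of size $i$, in which each nonempty set $K$ with $|K|\le i$ lies in at most $\lambda^{i-|K|}$ members. In a family of $j$-sets, a set $K$ with $|K|<j$ is \emph{heavy} if it lies in at least $\lambda^{j-|K|}$ members.

Suppose that $K$ is an inclusion-maximal heavy set. Choose $\lambda^{j-|K|}$ members containing $K$, and remove $K$ from each. By maximality, the result is a $(j-|K|)$-batch. We call it \emph{the batch of $K$}.

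\paragraph{The state.}
The encoder maintains an antichain $\cD$ of nonempty sets of size at most $w$, none of which is a subset of $S$. Initially $\cD$ is empty. Let $\cD_j$ denote its members of size $j$. A set is \emph{live} if it contains no member of $\cD$. To \emph{insert} a live set is to add it to $\cD$ and delete its proper supersets from $\cD$. An inserted set never becomes live again, so there are at most $(n+1)^w$ insertions in total.

\paragraph{Cleaning.}
While some $\cD_j$ has a nonempty heavy set, take the least such $j$, a maximal nonempty heavy set $K$ in $\cD_j$, and its batch $\cB$. The set $K$ and the members of $\cB$ are proper subsets of members of the antichain, so they are live.
\begin{itemize}
\item If $S$ satisfies $\cB$, then $K\not\subseteq S$, since otherwise a member of $\cD_j$ would be a subset of $S$. Insert $K$.
\item Otherwise, insert all members of $\cB$. This is a \emph{paid} step.
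\end{itemize}

\paragraph{Computing $F^*$ from $\cD$.}
Start with the live members of $F$. While the $j$-sets of the current family have a heavy set for some $j\ge1$, take a maximal heavy set $K$, which may be empty, and its batch $\cB$. \emph{Presume} that $S$ satisfies $\cB$, and replace all members containing $K$ by the single set $K$.

Each replacement makes the family smaller, so there are at most $(n+1)^w$ of them. All members remain live, and hence so do the members of each $\cB$. The final family $F^*$ has fewer than $\lambda^j$ sets of each size $j\ge1$, because the empty set is not heavy.

Discarding sets that are not live does not change whether $S$ satisfies the family. A replacement whose presumption is correct does not change it either, since $K\subseteq S$ then implies that $S$ contains one of the replaced members. So $F^*$ is as required if all its presumptions are correct.

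\paragraph{The encoder.}
While the computation of some $F^*$ makes a wrong presumption, the encoder inserts all members of the offending batch, and then cleans. This insertion is also a paid step. The process terminates, and at its end all presumptions are correct.

The advice lists these outer steps in order, each by $F$ and the index of the replacement. It also lists the serial numbers of the paid cleaning steps. This takes $O_w(\log n)$ bits per paid step, and allows the decoder to replay the process and recover the final $\cD$ without knowing $S$.

\paragraph{The number of paid steps.}
The family $\cD_i$ receives new sets only when it has no nonempty heavy set. For outer steps this holds because cleaning has finished, and for cleaning steps it holds by the minimality of $j$. Each step adds one set or one batch. So at all times, a nonempty set $K$ with $|K|<i$ lies in at most $2\lambda^{i-|K|}$ members of $\cD_i$. In particular, $|\cD_i|\le2n\lambda^{i-1}$.

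Let $a_i$ be the number of $i$-sets ever inserted. Each of them either survives to the end or is deleted by the insertion of a smaller set. Therefore
\[
a_i\le2n\lambda^{i-1}+\sum_{h=1}^{i-1}2\lambda^{i-h}a_h,
\]
and induction gives $a_i=O_w(n\lambda^{i-1})$. A paid step inserts $\lambda^i$ sets of some size $i$. Hence there are at most $\sum_{i\le w}a_i/\lambda^i=O_w(n/\lambda)$ paid steps. \qed

\end{document}
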